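\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,theorem}
\theorembodyfont{\itshape}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theorembodyfont{\rmfamily}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\G{\mathbb{G}}
\def\la{\langle}
\def\ra{\rangle}
\def\qed{\hfill$\Box$\par\medskip}

\title{\bf Herman Rings and Area-Preserving\\[2mm]
Automorphisms of Affine Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that an area-preserving loxodromic automorphism of a normal
complex affine surface has no Herman ring, and that on each of its
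bounded Fatou components an iterate belongs to a Hamiltonian circle
action. This applies, for all parameters, to pseudo-Anosov maps on cubic
surfaces of Markov type and to the nonlinear monodromy of Painlev\'e VI.
The proof rests on a rigidity theorem: if the set of bounded orbits of a
loxodromic automorphism carries a nonzero homology class of
self-intersection zero, then the surface is the algebraic torus or the
Cayley cubic.
\end{abstract}

\section{Introduction} \label{sec:intro}

This paper decides whether an automorphism of a complex affine surface
that has dynamical degree greater than one and preserves a holomorphic
$2$-form can have a rotation domain of rank two. On a bounded Fatou
component of a volume-preserving map, an iterate generates a compact
torus, whose dimension is called the rank \cite{BS,Bedford}. McMullen
\cite{McMullen} found Siegel disks of rank two on non-projective K3
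surfaces and showed that there are none on projective ones. Indeed an
invariant area form makes the two multipliers at a fixed point resonant.
This leaves the possibility of domains without periodic points, the
two-dimensional Herman rings. Moncet \cite{Moncet} obtained them for a
birational map, and Cao \cite{Cao} has recently constructed them for an
area-preserving automorphism of a projective K3 surface. Krikorian
\cite{Krikorian} has found exotic rotation domains for H\'enon maps whose
Jacobian has modulus one.

For area-preserving maps of $\C^2$, Herman rings are excluded by Stokes'
theorem, since an invariant torus in the ring would have a nonzero
period. This obstruction is absent on the cubic surfaces of Markov type,
which are the character varieties of the once-punctured torus and of the
four-punctured sphere. Each of them contains tori with nonzero period.
Their automorphisms have a well developed ergodic theory
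\cite{Cantat,IU}, but much less is known about their Fatou sets. Rebelo
and Roeder \cite[Theorem K]{RR1} proved that, for generic parameters, a
bounded Fatou component of the whole modular group has a cyclic
stabilizer, and they raised the problem of the existence of such
components \cite{RR2}. To our knowledge it has remained open whether a
single automorphism of these surfaces can have a Herman ring.

We show that there is no Herman ring on any affine surface. Since a ring
contains no periodic point to examine, we study its effect at infinity.
The forward and backward basins of infinity are Reinhardt domains. An
invariant torus with nonzero period disconnects their intersection, and
an energy inequality then forces the Green functions to be linear. This
inequality is a foliated form of the classical one of Gr\"otzsch for
disjoint ring domains (see \cite{Ahlfors}), and the dynamics puts us in
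its case of equality. The surface can then be reconstructed from the two
basins.

Let $X$ be a normal complex affine surface and $\pi:S\to X$ its minimal
resolution, with exceptional set $E$. An algebraic automorphism $f$ of
$X$ lifts to $S$, and the lift is also denoted by $f$. We call $f$
{\sl loxodromic} if its first dynamical degree is greater than $1$, and
{\sl area-preserving} if $f^*\omega=\omega$ for some holomorphic $2$-form
$\omega\not\equiv0$ on $S$. Let $K\subset S$ be the set of points whose
two-sided orbit is relatively compact. It contains $E$ and is unchanged
when $f$ is replaced by an iterate.

\begin{definition} \label{def:ring}
A {\sl bounded Fatou component} is a connected component of the interior
of $K\setminus E$. A {\sl quasi-periodic torus} is a smoothly embedded
real $2$-torus in $S\setminus E$, invariant under an iterate of $f$, on
which this iterate is smoothly conjugate to a translation with dense
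orbits. A {\sl Herman ring} is an open subset of $S\setminus E$,
invariant under an iterate of $f$, on which this iterate is
biholomorphically conjugate to a rotation
$(u,v)\mapsto(e^{2\pi i\alpha}u,e^{2\pi i\beta}v)$ of a product of two
annuli, with $1,\alpha,\beta$ linearly independent over $\Q$.
\end{definition}

A Herman ring is a union of quasi-periodic tori. Our first main theorem
excludes both.

\begin{theorem} \label{thm:main1}
Let $f$ be an area-preserving loxodromic automorphism of a normal complex
affine surface.
\begin{enumerate}
\item The map $f$ has no quasi-periodic torus, and hence no Herman ring.
\item Every bounded Fatou component $U$ is invariant under an iterate
$f^k$ that generates a dense subgroup of a circle in $\mathrm{Aut}(U)$.
The generator $\xi$ of this circle action satisfies $i_\xi\omega=dH$ for
a nonconstant holomorphic function $H$ on $U$, and $H\circ f^k=H$.
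\end{enumerate}
\end{theorem}

The second main theorem, from which the first is derived, does not
require an invariant form. Put $\G:=(\C^*)^2$ and call
$\{|w_1|=|w_2|=1\}\subset\G$ the {\sl unit torus}. The {\sl Cayley cubic}
is the quotient of $\G$ by the involution $w\mapsto w^{-1}$. Homology is
taken with rational coefficients, and a class in $H_2(S)$ is
{\sl isotropic} if its self-intersection number is zero.

\begin{theorem} \label{thm:main2}
Let $f$ be a loxodromic automorphism of a normal complex affine surface
$X$. Assume that
\begin{itemize}
\item[$(*)$] every neighborhood of $K$ contains a $2$-cycle whose class
in $H_2(S)$ is nonzero and isotropic.
\end{itemize}
Then there is an algebraic isomorphism of $X$ onto $\G$ or onto the
Cayley cubic which carries $\pi(K)$ onto the unit torus or onto its
quotient, respectively. In particular $K$ has empty interior.
\end{theorem}

\begin{remark}
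In Theorem \ref{thm:main1} one cannot replace ``affine'' by
``projective'', by \cite{Cao}. Nor can one weaken the invariance of
$\omega$ to that of $\omega\wedge\overline\omega$, since H\'enon maps
with Jacobian of modulus one may have Siegel disks of rank two. The
theorem does not say whether components of rank one exist. That question
includes the problem of linearization at a resonant fixed point pointed
out in \cite{McMullen}, and it is not settled here.
\end{remark}

Section \ref{sec:pre} recalls the behavior of loxodromic automorphisms
at infinity, and Section \ref{sec:iso} determines the isotropic classes.
The central argument is in Section \ref{sec:basins}. The main theorems
are proved in Section \ref{sec:proofs} and applied to cubic surfaces and
to Painlev\'e VI in Section \ref{sec:cubic}.

\section{Preliminaries} \label{sec:pre}

For an integer matrix $A=(a_{ij})$ we write
$w^A=(w_1^{a_{11}}w_2^{a_{12}},\,w_1^{a_{21}}w_2^{a_{22}})$. Products,
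exponentials and absolute values of vectors are taken componentwise.

\begin{remark} \label{rem:torus}
A loxodromic automorphism of $\G$ has the form $w\mapsto c\,w^A$, where
$A\in GL_2(\Z)$ has no eigenvalue of modulus one. It has a fixed point,
so it is conjugate by a translation to $w\mapsto w^A$, for which $K$ is
the unit torus. Thus Theorem \ref{thm:main2} holds when $X\cong\G$.
\end{remark}

All other surfaces are covered by the following theorem of Abboud
\cite{Abboud1}; see also \cite[Proposition 10.1]{Abboud2}. He states it
for completions of $X$, and resolving the singular points of $X$ changes
nothing near the boundary.

\begin{theorem}[\cite{Abboud1}] \label{thm:infinity}
Let $f$ be a loxodromic automorphism of a normal affine surface
$X\not\cong\G$. After replacing $f$ by an iterate, there exist a smooth
projective surface $Y\supset S$, with $D:=Y\setminus S$ a normal crossing
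divisor, and two distinct points $p_+,p_-\in D$ such that
\begin{enumerate}
\item $f^{\pm1}$ extends holomorphically to $Y\setminus\{p_\mp\}$ and
maps $D\setminus\{p_\mp\}$ to $p_\pm$;
\item $p_\pm$ is an attracting fixed point of $f^{\pm1}$.
\end{enumerate}
\end{theorem}

These properties pass to further iterates. We assume them until the end
of Section \ref{sec:basins}. The two basins of infinity
\[
U^\pm:=\{\,y\in S: f^{\pm n}(y)\to p_\pm \mbox{ as } n\to+\infty\,\}
\]
are open and invariant, and $U^+\cup U^-\cup D$ is a neighborhood of $D$.
Hence $S\setminus(U^+\cup U^-)$ is compact and invariant, so that
\[
K=S\setminus(U^+\cup U^-).
\]
In particular $K$ is compact.

We shall also use two standard facts about groups. The automorphism
group of a Kobayashi hyperbolic manifold is a Lie group acting properly
\cite{Kobayashi}. A locally compact group with a dense cyclic subgroup is
either compact or discrete and infinite cyclic.

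\section{Isotropic Cycles on Affine Surfaces} \label{sec:iso}

This section shows that isotropic classes come from the points $p_\pm$.
Let $W$ be the kernel of $H_2(S)\to H_2(Y)$.

\begin{lemma} \label{lem:W}
The isotropic classes are exactly the elements of $W$. In particular
$f_*W=W$.
\end{lemma}

{\it Proof}. The Jacobian of $f$ vanishes at $p_+$, because $f$ contracts
a curve through this point. So $f^*$ strictly increases the order of
vanishing at $p_+$ of any nonzero holomorphic $2$-form on $Y$. The
injective endomorphism $f^*$ of $H^0(Y,\Omega^2)$ therefore has no
eigenvector, and $H^0(Y,\Omega^2)=0$. By the Hodge index theorem the
intersection form on $H_2(Y)$ has exactly one positive direction.

The pole divisor in $Y$ of a general linear function on $X\subset\C^n$ is
supported on $D$ and has positive self-intersection. The image of
$H_2(S)$ is orthogonal to it, so the intersection form is negative
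definite on this image. \qed

If $p_\pm$ is a node of $D$, choose local coordinates in which
$D=\{z_1z_2=0\}$, and let $\delta_\pm\in H_2(S)$ be the class of a small
torus $\{|z_1|=|z_2|=r\}$.

\begin{proposition} \label{prop:nodes}
Assume that $W\ne0$. Then $p_+$ and $p_-$ are nodes of $D$, and
$W=\Q\delta_+=\Q\delta_-$. Near $p_\pm$ we have
\begin{equation} \label{eqn:local}
f^{\pm1}(z)=z^{A_\pm}\,e^{g_\pm(z)},
\end{equation}
where $g_\pm$ is holomorphic and $A_\pm\in GL_2(\Z)$ has positive
entries.
\end{proposition}

{\it Proof}. By symmetry it suffices to treat $p_+$. Let $F$ be the
finite set consisting of $p_-$ and the nodes of $D$. The space $W$ is the
image of $H_3(Y,S)$ under the boundary map. Since
$H_3(Y,Y\setminus F)=0$, it is also the image of $H_3(Y\setminus F,S)$.
The Thom isomorphism identifies the latter group with
$H_1(D\setminus F)$. Hence $W$ is spanned by arbitrarily thin tubes
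around loops in $D\setminus F$.

Let $\Delta$ be a small bidisk centered at $p_+$. The map $f$ sends such
a tube, if it is thin enough, into $\Delta\setminus D$. So $W=f_*W$ lies
in the image of $H_2(\Delta\setminus D)$. If $D$ were smooth at $p_+$,
this group would be zero. Therefore $p_+$ is a node and $W=\Q\delta_+$.

Near $p_+$ each component of $f$ vanishes on both branches of $D$, and it
vanishes nowhere else because $f(S)=S$. This gives (\ref{eqn:local}) with
a positive integer matrix $A_+$. We have
$f_*\delta_+=(\det A_+)\,\delta_+$. As $f_*$ is an automorphism of the
integral homology, its rational eigenvalues are $\pm1$. \qed

\section{Dynamics on the Basins of Infinity} \label{sec:basins}

Throughout this section we assume that $W\ne0$. Replacing $f$ by $f^2$,
we may assume that $\det A_\pm=1$. Then $A_\pm$ has trace at least $3$,
and its eigenvalues $\lambda_\pm>1$ and $\lambda_\pm^{-1}$ are
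irrational. By the Perron--Frobenius theorem there is a linear form
$\ell_\pm$ on $\R^2$ with positive coefficients such that
$\ell_\pm\circ A_\pm=\lambda_\pm\ell_\pm$.

The local part of the next lemma is a case of the normal form for rigid
germs \cite{Favre}. For cubic surfaces the global part is due to Cantat
\cite{Cantat}.

\begin{lemma} \label{lem:chart}
There is a biholomorphism of $U^\pm$ onto the domain
$\{w\in\G:\ell_\pm(-\log|w|)>0\}$ which conjugates $f^{\pm1}$ to
$w\mapsto w^{A_\pm}$. It extends to a coordinate system at $p_\pm$ in
which $D=\{w_1w_2=0\}$.
\end{lemma}

{\it Proof}. We treat $U^+$ and drop the subscripts. Since $A-I$ is
invertible, we can rescale $z$ so that $g(0)=0$. As $f(z)=O(\|z\|^2)$,
the iterates $f^n$ tend to $0$ faster than any exponential on a small
bidisk. So the series $h:=\sum_{n\ge0}A^{-n-1}g\circ f^n$ converges
there. It satisfies $Ah=g+h\circ f$, which means that the coordinates
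$w:=z\,e^{h(z)}$ conjugate $f$ to $M(w):=w^A$.

The formula $M^{-n}\circ w\circ f^n$, with $n$ large, extends $w$ to
$U^+$. The extension is injective because $f$ and $M$ are. Its image
consists of the points of $\G$ whose orbits under $M$ tend to $(0,0)$,
and these are the points with $\ell(-\log|w|)>0$. \qed

We denote the chart on $U^-$ by $w$ and the chart on $U^+$ by $w'$. Put
$x=-\log|w|$ and $x'=-\log|w'|$. Diagonalizing $A_\pm$, we choose linear
coordinates $(s,t)$ for $x$ and $(s',t')$ for $x'$, with $t=\ell_-(x)$
and $s'=\ell_+(x')$, such that
\[
\begin{array}{lll}
U^-=\{t>0\},&\quad&(s,t)\circ f=(\lambda_-s,\ \lambda_-^{-1}t),\\[1mm]
U^+=\{s'>0\},&&(s',t')\circ f=(\lambda_+s',\ \lambda_+^{-1}t').
\end{array}
\]
The fibers of the map $(s,t)$ are real tori $T(s,t)\subset U^-$, each
representing $\pm\delta_-$. Define the Green functions by $G^+:=s'$ on
$U^+$ and $G^-:=t$ on $U^-$, both extended by zero to $S$. Thus $G^\pm$
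is positive and pluriharmonic on $U^\pm$, and
$G^\pm\circ f^{\pm1}=\lambda_\pm G^\pm$.

\begin{lemma} \label{lem:green}
The functions $G^\pm$ are continuous on $S$. There is a constant $c>0$
such that the two domains
\[
\Sigma_\pm:=\{\,t>0,\ \pm st>c\,\}\subset U^-
\]
lie in $U^+$. Moreover there are constants $\alpha_\pm>0$ such that the
mean value of $G^+$ on any torus $T(s,t)\subset\Sigma_\pm$ is
$\alpha_\pm|s|$.
\end{lemma}

{\it Proof}. Let $B^\pm$ be the intersections of $S$ with disjoint small
closed bidisks at $p_\pm$, in the coordinates of Lemma \ref{lem:chart}.
Then $f^{\pm1}(B^\pm)\subset B^\pm$, so $S\setminus B^-$ is forward
invariant. Every forward orbit eventually lies outside $B^-$, since $t$
has a positive lower bound on $B^-$. By Theorem \ref{thm:infinity} the
open set
\[
Q:=S\setminus\bigl(f^{-1}(B^+)\cup B^-\bigr)
\]
is relatively compact in $S$.

If $y\in Q\cap U^+$, there is an $n\ge0$ with $f^n(y)\in Q$ and
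$f^{n+1}(y)\notin Q$. Then $f^{n+2}(y)$ belongs to
$B^+\cap f^2(\overline Q)$, which is a compact subset of $U^+$. Hence
$G^+$ is bounded on $Q$, say by $b$. If $y\notin U^+$, then for every
large $n$ the set $f^{-n}(Q)$ is a neighborhood of $y$ on which
$G^+\le b\lambda_+^{-n}$. So $G^+$ is continuous, and by symmetry so is
$G^-$.

The orbit of a point of $U^-\setminus U^+$ has a last point in $B^-$.
This point lies in $B^-\cap f^{-1}(\overline Q)$, a compact subset of
$U^-$. Since the function $st$ is invariant, it is bounded on
$U^-\setminus U^+$. This gives the constant $c$.

The mean of $G^+$ over the tori in $\Sigma_\pm$ is pluriharmonic and
depends only on $(s,t)$. It is therefore an affine function $m(s,t)$.
It is positive and satisfies
$m(\lambda_-s,\lambda_-^{-1}t)=\lambda_+m(s,t)$. Since $\lambda_\pm>1$,
its constant term and its coefficient of $t$ vanish. \qed

The vanishing of these two terms will give the case of equality in
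Proposition \ref{prop:energy}. First we translate condition $(*)$ into a
property of the basins.

\begin{proposition} \label{prop:separate}
If $(*)$ holds, then $\Sigma_+$ and $\Sigma_-$ lie in different connected
components of $U^+\cap U^-$.
\end{proposition}

{\it Proof}. Put $P:=\{s=0,\ t\ge1\}\subset U^-$. The line $s=0$ is
spanned by a positive eigenvector of $A_-$, so the points of $P$ tend to
$p_-$ as $t\to\infty$. Thus $P$ is an orientable $3$-manifold, properly
embedded in $S$, with boundary $T:=T(0,1)$. It is the union of the
backward images of the compact set $P\cap\{t\le\lambda_-\}$, so $G^+$ is
bounded on $P$.

Removing a thin regular neighborhood of $D$, we obtain a relatively
compact open set $S'\subset S$ which contains $K\cup T$ and for which
$H_2(S')\to H_2(S)$ is an isomorphism. Choose $R>1$ such that $G^+<R$ on
$P\cup S'$ and $G^-<R$ on $S'$. By Lemma \ref{lem:green} there are points
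$a_\pm\in\Sigma_\pm$ at which both Green functions exceed $R$.

Suppose that a path $\gamma$ joins $a_-$ to $a_+$ in $U^+\cap U^-$. In
logarithmic coordinates the universal covers of $U^+$ and $U^-$ are
half-spaces of $\C^2$. So $\gamma$ is homotopic in $U^\pm$, with fixed
endpoints, to the image $\gamma^\pm$ of a straight segment. By convexity
$G^\pm>R$ on $\gamma^\pm$. Hence both paths miss $S'$, and $\gamma^+$
misses $P$. Along $\gamma^-$ the function $s$ is affine and changes sign,
so $\gamma^-$ crosses $P$ exactly once, transversally.

The two homotopies form a compact $2$-chain $C$ in $S\setminus K$ with
$\partial C=\gamma^--\gamma^+$. We have
\[
C\cdot T=C\cdot\partial P=\pm\,\partial C\cdot P=\pm1.
\]
The complement in $S'$ of the support of $C$ is a neighborhood of $K$. By
$(*)$, Lemma \ref{lem:W} and Proposition \ref{prop:nodes}, it contains a
rational cycle $Z$ homologous to $T$ in $S$, hence in $S'$. Since
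$\partial C$ misses $S'$, we obtain $C\cdot T=C\cdot Z=0$, a
contradiction. \qed

\begin{proposition} \label{prop:energy}
Assume that $\Sigma_+$ and $\Sigma_-$ lie in different components
$\Omega_+$ and $\Omega_-$ of $U^+\cap U^-$. Then
\[
U^+\cap U^-=\Omega_+\cup\Omega_-,\qquad
\Omega_\pm=\{\,t>0,\ \pm s>0\,\},
\]
and $G^+=\alpha_\pm|s|$ on $\Omega_\pm$.
\end{proposition}

{\it Proof}. Define a function $u$ on $U^-$ by $u:=\pm G^+/\alpha_\pm$ on
$\Omega_\pm$ and $u:=0$ elsewhere. It is continuous, because $G^+$ is
continuous and vanishes on the boundary of $\Omega_\pm$ in $U^-$. It is
pluriharmonic where it is nonzero.

Fix $t>0$ and write $w=\exp(-x-i\theta)$. The level set of $t$ is
$\R\times(\R/2\pi\Z)^2$, with coordinates $(s,\theta)$. Let $v\in\R^2$ be
the vector with $s(v)=1$ and $t(v)=0$, and put
$\partial_\sigma:=v_1\partial_{\theta_1}+v_2\partial_{\theta_2}$. The
level set is foliated by the holomorphic curves
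$\zeta\mapsto w\exp(-\zeta v)$. Hence
\begin{equation} \label{eqn:harmonic}
(\partial_s^2+\partial_\sigma^2)\,u=0\qquad\mbox{where } u\ne0.
\end{equation}

Denote the mean with respect to $\theta$ by $\la\,\cdot\,\ra$, and let
$u_m(s):=\la u\,e^{-im\cdot\theta}\ra$ for $m\in\Z^2$. On each of the
half-lines $\pm s>c/t$ the function $u$ is smooth and of constant sign.
There Lemma \ref{lem:green} and (\ref{eqn:harmonic}) give
\[
u_0(s)=s,\qquad |u_m(s)|\le|s|,\qquad
u_m''=\nu_m^2u_m,\quad\mbox{where }\ \nu_m:=|m\cdot v|.
\]
We have $\nu_m>0$ for $m\ne0$, because $v$ is an eigenvector of $A_-$
with irrational eigenvalue. The linear bound then shows that, on each
half-line, $u_m$ is a constant multiple of $e^{-\nu_m|s|}$. For $L>c/t$,
Parseval's formula yields
\begin{equation} \label{eqn:parseval}
\Bigl[\la u\,\partial_su\ra\Bigr]_{s=-L}^{s=L}
=2L-\sum_{m\ne0}\nu_m\bigl(|u_m(L)|^2+|u_m(-L)|^2\bigr).
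\end{equation}

We now bound the left-hand side from below. Given $\varepsilon>0$, take a
smooth function $\phi:\R\to\R$ that vanishes near $0$ and satisfies
$0\le\phi'\le1$ and $|\phi(r)-r|\le\varepsilon$. Write
$\nabla=(\partial_s,\partial_\sigma)$. Both $\phi(u)$ and
$\phi(u)\nabla u$ are smooth on the whole level set, since they vanish
near the zeros of $u$. By (\ref{eqn:harmonic}),
\[
|\nabla\phi(u)|^2\le\phi'(u)|\nabla u|^2
=\nabla\cdot\bigl(\phi(u)\nabla u\bigr),
\]
and therefore
\[
0\le|\nabla(\phi(u)-s)|^2
\le\nabla\cdot\bigl(\phi(u)\nabla u\bigr)-2\,\partial_s\phi(u)+1.
\]
Take the mean in $\theta$, which kills the derivatives
$\partial_\sigma$, and integrate over $|s|\le L$. The result is
\[
0\le\Bigl[\la\phi(u)\,\partial_su\ra
-2\la\phi(u)\ra\Bigr]_{s=-L}^{s=L}+2L.
\]
Letting $\varepsilon\to0$ and using $\la u\ra=\pm L$ at $s=\pm L$, we see
that the left-hand side of (\ref{eqn:parseval}) is at least $2L$. Thus
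$u_m(\pm L)=0$ for every $m\ne0$.

Since $t$ and $L>c/t$ are arbitrary, $u=s$ on $\Sigma_\pm$. By analytic
continuation $u=s$ on $\Omega_\pm$, so that
$\Omega_\pm\subset\{t>0,\ \pm s>0\}$. By continuity $G^+=\alpha_\pm|s|>0$
at any limit point of $\Omega_\pm$ in this connected domain. Hence
$\Omega_\pm$ is closed in the domain and equals it. Finally $G^+=0$ on
$\{s=0\}$, again by continuity. \qed

\section{Proofs of the Main Theorems} \label{sec:proofs}

We begin with the rigidity theorem and then deduce the dynamical one.

\medskip\noindent
{\it Proof of Theorem \ref{thm:main2}}. By Remark \ref{rem:torus} we may
assume that $X\not\cong\G$. Condition $(*)$ implies that $W\ne0$, so
Section \ref{sec:basins} applies. The condition is symmetric in $f$ and
$f^{-1}$, and we apply Propositions \ref{prop:separate} and
\ref{prop:energy} to both maps. After changing the sign of $t'$ if
necessary, we find that $\Omega_\pm=\{s'>0,\ \pm t'>0\}$ in the chart
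$w'$, and that
\begin{equation} \label{eqn:transition}
(s',t')=\pm(\alpha_\pm s,\ \beta_\pm t)\qquad\mbox{on }\Omega_\pm,
\end{equation}
with constants $\alpha_\pm,\beta_\pm>0$.

Thus $x'=N_\pm x$ on $\Omega_\pm$ for invertible real matrices $N_\pm$. A
holomorphic function with zero real part is locally constant, so
$d\log w'=N_\pm\,d\log w$. The domain $\Omega_\pm$ is a union of
coordinate tori in each of the two charts. Integration over their circles
shows that $N_\pm$ and $N_\pm^{-1}$ have integer entries. Consequently
$w'=\psi_\pm(w)$ on $\Omega_\pm$, where $\psi_\pm(w)=c_\pm w^{N_\pm}$ is
an automorphism of $\G$ and $c_\pm$ lies in the unit torus.

The chart $\widetilde w:=\psi_+^{-1}\circ w'$ identifies $U^+$ with
$\{s>0\}\subset\G$. It equals $w$ on $\Omega_+$ and $\iota(w)$ on
$\Omega_-$, where
\[
\iota(w):=\psi_+^{-1}\psi_-(w)=c_0\,w^N,\qquad N\in GL_2(\Z),
\]
and $c_0$ lies in the unit torus. By (\ref{eqn:transition}) the matrix
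$N$ is diagonalizable with negative eigenvalues. So either $N=-I$, or $N$
has no eigenvalue of modulus one.

Let $h$ be a regular function on $X$. In the chart $w$ it is a Laurent
series $\widehat h=\sum h_mw^m$ converging on $\{t>0\}$. In the chart
$\widetilde w$ it is a Laurent series converging on $\{s>0\}$. The two
series coincide, because the charts agree on $\Omega_+$. The domain of
convergence of a Laurent series is logarithmically convex, and the convex
hull of these two half-planes is $\R^2$. Hence $\widehat h$ converges on
all of $\G$. Comparing the charts on $\Omega_-$, we get
$\widehat h\circ\iota=\widehat h$. With $m$ regarded as a row vector, it
follows that
\begin{equation} \label{eqn:coeff}
|h_{mN}|=|h_m|,\qquad \sum_m|h_m|<\infty.
\end{equation}
If $N\ne-I$, every $m\ne0$ has an infinite orbit under $N$, so
(\ref{eqn:coeff}) forces every $h$ to be constant. This is impossible on
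an affine surface. Therefore $N=-I$. A translation by a square root of
$c_0$ then identifies $\G/\iota$ with the Cayley cubic.

Since $h$ is meromorphic at $p_-$, the support of $\widehat h$ lies in a
translate of $\Z_{\ge0}^2$. By (\ref{eqn:coeff}) this support is
symmetric about the origin, so it is finite. Thus the ring homomorphism
$h\mapsto\widehat h$ defines a morphism of affine varieties
$\chi:\G/\iota\to X$, which inverts the two charts.

Let $\Pi\subset\G/\iota$ be the image of the unit torus. The morphism
$\chi$ maps the complement of $\Pi$ onto $X\setminus\pi(K)$, and on this
complement
\[
G^+\circ\chi=\alpha_+|s|,\qquad G^-\circ\chi=|t|.
\]
Two points outside $\Pi$ with the same image therefore have
representatives in the same chart, so they are equal. The same formulas
show that $\chi$ is proper, hence finite. Points outside a compact subset
of $X$ have exactly one preimage, so $\chi$ has degree one. As $X$ is
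normal, $\chi$ is an isomorphism, and $\chi(\Pi)=\pi(K)$. \qed

\noindent
{\it Proof of Theorem \ref{thm:main1}}. (1) Let $T$ be a quasi-periodic
torus. It is contained in $K$. The translation has dense orbits, so the
restriction of $\omega$ to $T$ is $a\,d\theta_1\wedge d\theta_2$ for some
constant $a\in\C$.

Suppose that $a=0$. The zero set of $\omega$ is closed and invariant, so
$T$ is either contained in this complex curve or disjoint from it. In the
second case $a=0$ says that every tangent plane of $T$ is a complex line.
In both cases $T$ is a compact complex curve in the affine surface $X$,
which is impossible.

So $a\ne0$. Then $\int_T\omega\ne0$, and the class of $T$ in $H_2(S)$ is
nonzero. Moreover $T$ is totally real, so its normal bundle is isomorphic
to its tangent bundle and $T\cdot T=0$. Theorem \ref{thm:main2} now
applies. If $X\cong\G$, then $T=K$, which contains a fixed point by
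Remark \ref{rem:torus}. If $X$ is the Cayley cubic, then $T$ is embedded
in the four-punctured sphere $K\setminus E$. Both are absurd.

\smallskip
(2) Let $U$ be a bounded Fatou component. The first step follows the
argument of Bedford and Smillie \cite{BS}. The invariant measure
$\omega\wedge\overline\omega$ is finite on $K$ and positive on nonempty
open sets, so $f^k(U)=U$ for some $k\ge1$. Being a bounded domain in the
smooth part of $X$, the manifold $U$ is Kobayashi hyperbolic. Let
$\Gamma$ be the closure in $\mathrm{Aut}(U)$ of the group generated by
$f^k$. It is infinite, because no iterate of $f$ is the identity. It is
not discrete, by properness of the action and Poincar\'e recurrence. So
$\Gamma$ is a compact abelian Lie group. After replacing $k$ by a
multiple, $\Gamma$ is a torus of dimension $r\ge1$. It preserves $\omega$
by continuity.

Take a circle subgroup $\{\rho_\theta:\theta\in\R/2\pi\Z\}$ of $\Gamma$,
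with generator $\xi$. Then $i_\xi\omega$ is a nonzero closed holomorphic
$1$-form on $U$. We claim that it is exact. A smooth loop $\gamma$ in $U$
sweeps out a $2$-cycle
$Z_\gamma:(\theta,\tau)\mapsto\rho_\theta(\gamma(\tau))$, and
\[
\int_{Z_\gamma}\omega=2\pi\int_\gamma i_\xi\omega.
\]
Since $U$ has real dimension four, a generic small perturbation $\gamma'$
of $\gamma$ misses the image of $Z_\gamma$. This image is invariant under
the circle, so $Z_{\gamma'}$ misses it as well. The two cycles are
homotopic, and hence $Z_\gamma\cdot Z_\gamma=0$. Now $Z_\gamma$ lies in
$K$, and $K$ has nonempty interior. By Theorem \ref{thm:main2} the class
of $Z_\gamma$ in $H_2(S)$ is zero. The integral above therefore vanishes,
and $i_\xi\omega=dH$ for a nonconstant holomorphic function $H$ on $U$.

Every $g\in\Gamma$ preserves $dH$. So $g\mapsto H\circ g-H$ is a
continuous homomorphism $\Gamma\to\C$, which is trivial because $\Gamma$
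is compact. Thus $H$ is invariant under $\Gamma$. The action of $\Gamma$
is effective, so the orbits of dimension $r$ fill a dense open subset of
$U$. Choose one on which $dH\ne0$. It is a compact submanifold of a
smooth level curve of $H$. If $r\ge2$, it would be a compact complex
curve in $X$. Hence $r=1$. \qed

\section{Cubic Surfaces and Painlev\'e VI} \label{sec:cubic}

We finish with the principal examples. For $\vartheta\in\C^4$ let
$X_\vartheta\subset\C^3$ be the surface
\[
x_1x_2x_3+x_1^2+x_2^2+x_3^2
-\vartheta_1x_1-\vartheta_2x_2-\vartheta_3x_3+\vartheta_4=0.
\]
It has at most simple singularities, and the form
\[
\omega=\frac{dx_1\wedge dx_2}{x_1x_2+2x_3-\vartheta_3}
\]
extends holomorphically to its minimal resolution $S_\vartheta$. The
divisor at infinity is a triangle. A small torus at one of its vertices
has period $\pm4\pi^2$, so $W\ne0$ for every $\vartheta$.

Let $\sigma_i$ be the involution that exchanges the two roots of the
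equation in the variable $x_i$. Let $f$ be a cyclically reduced word of
even length in which $\sigma_1,\sigma_2,\sigma_3$ all occur. Iwasaki and
Uehara \cite[Section 4]{IU} showed, for singular as well as smooth
$X_\vartheta$, that $f$ is loxodromic and preserves $\omega$, and that
$f$ and $f^{-1}$ contract the triangle to two distinct superattracting
vertices. This supplies Theorem \ref{thm:infinity} directly for these
surfaces.

Such words arise in two ways. Up to conjugacy and powers, they give the
actions of pseudo-Anosov mapping classes of the once-punctured torus and
of the four-punctured sphere on relative $SL_2(\C)$-character varieties
\cite{Cantat}. They also describe the sixth Painlev\'e equation. Call a
loop in $\mathbb P^1\setminus\{0,1,\infty\}$ {\sl non-elementary} if it
is not conjugate to a power of a simple loop around one puncture. The
Riemann--Hilbert correspondence lifts to a biholomorphism from the space
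of solution germs onto some $S_\vartheta$, and it conjugates the
nonlinear monodromy along a non-elementary loop to a conjugate of such a
word; see \cite{IIS} and \cite[Section 5]{IU}. Theorem \ref{thm:main1}
thus gives the following.

\begin{corollary}
For all boundary traces, a pseudo-Anosov mapping class of the
once-punctured torus, or a pure pseudo-Anosov mapping class of the
four-punctured sphere, has no Herman ring and no quasi-periodic torus on
the relative $SL_2(\C)$-character variety. The same holds, for all
parameters, for the nonlinear monodromy of Painlev\'e VI along a
non-elementary loop. On every bounded Fatou component of these maps some
iterate has a nonconstant holomorphic first integral.
\end{corollary}

\begin{example}
For $\vartheta=(0,0,0,-4)$ the map
\[
w\mapsto-\bigl(w_1+w_1^{-1},\ w_2+w_2^{-1},\ w_1w_2+w_1^{-1}w_2^{-1}\bigr)
\]
identifies $X_\vartheta$ with the Cayley cubic, and $f$ lifts to a
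monomial map of $\G$. The image of the torus $\{|w_1|=|w_2|=r\}$ is
isotropic and has nonzero period for every $r>1$, and it approaches $K$
as $r\to1$. So condition $(*)$ does hold on the Cayley cubic, as it does
on $\G$.
\end{example}

\begin{example}
For $\vartheta=(0,0,0,-d)$ with $0<d<4$, the surface $X_\vartheta$ is
smooth and its real locus has a compact component, the sphere of
$SU(2)$-characters. This sphere lies in $K$ and has self-intersection
$-2$. So the word ``isotropic'' cannot be removed from Theorem
\ref{thm:main2}.
\end{example}

\end{document}
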